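\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\U}{\mathrm U}
\newcommand{\F}{\mathcal F}
\newcommand{\RC}{\mathcal R}

\title{Distributed estimation of generalized matrix rank:\\
Nearly quadratic lower bounds and the cost of accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two machines hold $n\times n$ positive semidefinite matrices and wish to count
the eigenvalues of the sum that exceed a threshold. Zhang, Wainwright and Jordan
showed that a count of order $r$ can be estimated to relative error $r^{-1/2}$
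with $\widetilde\Theta(n)$ bits of randomized communication, and asked what
higher accuracy costs. We prove that for every $\alpha>0$ there is a constant
$c>0$ such that computing the rank requires $n^{2-\alpha}$ bits, even if all
nonzero eigenvalues lie in $(c,1]$. For constant thresholds with a sufficiently
small relative gap, we show that every relative error $\delta\le r^{-1/2}$
requires $n^{1-\alpha}\min\{r,1/(\delta^2r)\}$ bits. This is optimal up to the
factor $n^\alpha$ and logarithms, and up to logarithms alone when the gap is
inverse polylogarithmic. The proof transfers lower bounds for matrix-vector
queries to interactive protocols.
\end{abstract}

\section{Introduction}

The generalized rank $\rank(A,c)$ of a positive semidefinite matrix $A$ is the
number of its eigenvalues larger than $c$. It tells us how many principal
components to keep, and how large a sketch of $A$ must be. When $A$ is a sum of
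matrices stored on different machines, one would like to learn this number
without moving the matrices.

Zhang, Wainwright and Jordan~\cite{ZWJ} studied this problem with two
thresholds $c_1>c_2$, between which eigenvalues may be counted or ignored. They
proved that deterministic protocols need $\Omega(n^2)$ bits. For randomized
protocols and a count of order $r$, they showed that relative error
$\delta=r^{-1/2}$ costs $\widetilde\Theta(n)$ bits. They left smaller $\delta$
open, and asked whether a quadratic lower bound holds there. They singled out
the case in which each eigenvalue is zero or exceeds a constant. To our
knowledge, no superlinear randomized lower bound for two machines and constant
thresholds has been proved since.

In this paper we determine the dependence on $\delta$, up to a factor $n^\alpha$
whose exponent tends to zero with the gap between the thresholds. The cost is
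essentially $n/(\delta^2r)$ until the count becomes exact, where it reaches
$nr$. So repeating the algorithm of~\cite{ZWJ} is nearly the best way to gain
accuracy, and for exact rank, randomization saves little over sending a whole
matrix. We do not obtain the exponent $2$ itself at a fixed gap; see
Section~\ref{sec:discussion}.

Earlier lower bounds for rank concern problems without a spectral gap. Chu and
Schnitger~\cite{CS} treat deterministic singularity testing for integer
matrices. Over finite fields, quadratic randomized bounds are due to Sun and
Wang~\cite{SW}, Li et al.~\cite{LSWW}, and Sherstov and Storozhenko~\cite{SS}.
Recently Wang~\cite{Wang} proved the bound
$\Omega(\min\{n^{3/2}\sqrt{k\log n},\,n^2\log(nk)\})$ for singularity of a sum
of matrices with $k$-bit integer entries. Such bounds cannot survive a constant
gap, since the power method then tests singularity with $\widetilde O(n)$ bits.
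Meyer et al.~\cite{Hutch} use communication complexity to bound the number of
matrix-vector queries needed for trace estimation. Our argument runs from
queries to communication.

We draw on several earlier ideas. Interleaved products were studied by Gowers
and Viola~\cite{GV}, and over unitary groups by Arunachalam, Girish and
Lifshitz~\cite{AGL}. Fixing coordinates until a rectangle is spread is the
method of G\"o\"os et al.~\cite{GLMWZ}, and moment bounds for spread functions
are the theme of global hypercontractivity~\cite{KLLM}. Comparing one
distribution with two neighbors comes from the Gap-Hamming bound of Chakrabarti
and Regev~\cite{CR}. Rotational invariance underlies matrix-vector lower bounds
such as~\cite{BHSW}. We also use a coupling in the spirit of transportation
inequalities~\cite{Tal}, and the clock construction of~\cite{KSV}. The new
ingredient is a mixing theorem for spread subsets of $\U(N)^t$ whose measure may
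be as small as $\exp(-N^{2-\alpha})$.

\section{Background and problem formulation}

\subsection{Generalized matrix rank}

Each of $m\ge2$ machines holds a real $n\times n$ positive semidefinite matrix
$A_i$. As in~\cite{ZWJ}, the sum $A=\sum_iA_i$ satisfies $\|A\|\le1$ and
$r\le\rank(A,c_1)\le\rank(A,c_2)\le2r$, where $0\le c_2<c_1<1$. The machines
share random bits and write on a common blackboard for any number of rounds.
Messages are Borel functions. With probability at least $2/3$, the output
$\hat r$ must satisfy
\begin{equation}\label{eq:goal}
(1-\delta)\rank(A,c_1)\le\hat r\le(1+\delta)\rank(A,c_2).
\end{equation}
Let $\RC$ be the least worst-case number of bits written by such a protocol. We
prove lower bounds for two machines, Alice and Bob; any others hold zero.

\subsection{Basics of the unitary group}

Integrals use Haar probability measure unless another measure is named. We write
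$\|\cdot\|$ for the operator norm and $C,c$ for positive absolute constants. An
\emph{$i$-frame} is a matrix with $i$ orthonormal columns. We use the following
concentration inequality~\cite{MM}: if $F$ is $1$-Lipschitz on $\U(N)^t$ for the
metric $(\sum_s\|X_s-X_s'\|_F^2)^{1/2}$, then
\begin{equation}\label{eq:conc}
\PP[F\ge\E F+y]\le e^{-cNy^2}\qquad(y\ge0).
\end{equation}

The irreducible representations $\rho_\lambda$ of $\U(N)$ are indexed by
\emph{signatures}, that is, integer sequences
$\lambda_1\ge\dots\ge\lambda_N$. They extend holomorphically to invertible
matrices. The positive and the negative entries of $\lambda$ form two Young
diagrams, and the rows, columns and boxes of $\lambda$ are those of both
diagrams. Besides Schur orthogonality and the Weyl and hook-content dimension
formulas, we use three standard facts~\cite{GW}.
\begin{enumerate}
\item[(R1)] Take one factor $\Lambda^i\CC^N$ for each positive column of height
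$i$, and its dual for each negative column. The product of the highest weight
vectors generates $\rho_\lambda$ inside the tensor product of these factors.
\item[(R2)] The restriction of $\rho_\lambda$ to $I_j\oplus\U(N-j)$ contains
$\rho_\mu$ if and only if $\lambda_i\ge\mu_i\ge\lambda_{i+j}$ for all $i\le N-j$.
\item[(R3)] If $\lambda'$ is obtained by deleting some of the shortest rows of
each diagram, then $\rho_\lambda\subset\rho_{\lambda'}\otimes\rho''$. Here
$\rho''$ has one tensor factor $\mathrm{Sym}^l\CC^N$, or its dual, for each
deleted row of length $l$.
\end{enumerate}

\section{Main results and their consequences}

\subsection{Bounds for all accuracies}

Put $\Phi(r,\delta)=\min\{r,1/(\delta^2r)\}$, with $\Phi(r,0)=r$.

\begin{theorem}\label{thm:main}
There are absolute constants $C,\gamma_0,n_0>0$ such that the following holds
whenever $0<\gamma\le\gamma_0$, $100\le r\le n/4$ and $0\le\delta\le r^{-1/2}$.
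\begin{enumerate}
\item[(a)] If $c_1\le\gamma$ and $r\ge n_0$, then
\[
\RC\ge\frac{r^{1-C\gamma^{1/4}}}{\log^{70}r}\,\Phi(r,\delta),
\]
even if the spectrum of $A$ is promised to lie in $\{0\}\cup(c_1,1]$.
\item[(b)] If $c_1-c_2\le\gamma c_1$ and $n\ge n_0$, then
\[
\RC\ge\frac{n^{1-C\gamma^{1/4}}}{\log^{70}n}\,\Phi(r,\delta),
\]
even if $A$ is promised to have no eigenvalue in $(c_2,c_1]$.
\end{enumerate}
\end{theorem}

Part (a) concerns the ordinary rank. With $r=\lfloor n/4\rfloor$ and
$\delta\le1/r$, it gives the bound $n^{2-\alpha}$ for a constant $c_1$ depending
only on $\alpha$. The same bound holds for every sufficiently close pair of
thresholds, because one of the two parts applies whenever $c_1-c_2\le\gamma^2$.
The parameter $\gamma$ may depend on $n$. If it tends to zero, however slowly,
the bound is $n^{2-o(1)}$. If $\gamma=\log^{-4}n$, it is
$\widetilde\Omega(n^2)$.

For comparison we record what the algorithm of~\cite{ZWJ} achieves when it is
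repeated and its output is rounded. We claim no novelty for this bound, which is
proved in Appendix~\ref{app:upper}.

\begin{proposition}\label{prop:upper}
For $\delta\le r^{-1/2}$ we have
$\RC\le mn\,\Phi(r,\delta)\,\mathrm{poly}(\log(mn),(c_1-c_2)^{-1})$. Under the
promise of Theorem~\ref{thm:main}(a), with $c_2=0$, we may replace $n$ by $r$.
\end{proposition}

Thus both parts of Theorem~\ref{thm:main} have the right dependence on $r$ and
$\delta$. For two machines and $c_1-c_2=\gamma c_1$, with $c_1$ constant and
$\gamma=\log^{-4}n$, we get $\RC=\widetilde\Theta(n\,\Phi(r,\delta))$ throughout
the range of the theorem.

\subsection{From matrix-vector queries to communication}

From now on $N$ is sufficiently large, and we fix parameters with
\begin{equation}\label{eq:par}
\begin{gathered}
\log^{10}N\le\xi\le N^{1/8},\qquad \ell=\frac{\log N}{\log\xi},\qquad
10^7\ell^2\le t\le\log^2N,\\
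L=\lfloor N/\xi\rfloor,\qquad D=\lfloor N/\xi^3\rfloor .
\end{gathered}
\end{equation}
All $o(\cdot)$ estimates are uniform in these parameters. Alice receives
$X=(X_1,\dots,X_t)$ and Bob receives $Y=(Y_1,\dots,Y_t)$, both in $\U(N)^t$.
They are interested in the product
\[
M(X,Y)=Y_tX_t\cdots Y_1X_1 .
\]
Call a signature \emph{admissible} if it has at most $D$ positive and at most
$D$ negative entries. Call a nonnegative function on a unitary group admissible
if it is a uniform limit of linear combinations of matrix coefficients of
admissible representations. By (R2), if $w$ is admissible, then so is
$M'\mapsto w(G'(I_q\oplus M')G^*)$ for any unitaries $G,G'$.

\begin{theorem}\label{thm:lift}
Let $w,w'$ be admissible on $\U(N)$, and let $0\le Q\le N/4$ be an integer.
Suppose that for all $0\le q\le Q$ and all $q$-frames $V,W$, a Haar matrix $M$
satisfies
\begin{equation}\label{eq:hyp}
\E[w(M)\mid MV=W]\le0.9\,\E[w'(M)\mid MV=W].
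\end{equation}
Then for all measurable $S,S'\subset\U(N)^t$,
\[
\iint_{S\times S'}(w-w')(M(X,Y))\,dX\,dY\le e^{-D(Q+1)/(2t)}\int(w+w').
\]
\end{theorem}

Condition~\eqref{eq:hyp} says that no outcome of $Q$ matrix-vector queries
favors $w$ over $w'$. The conclusion says the same of the transcripts of a
protocol, up to an error that is negligible below about $DQ/t$ bits. Each query
is therefore worth nearly $N$ bits.

\section{Proofs}

We derive Theorem~\ref{thm:main} from Theorem~\ref{thm:lift}, and
Theorem~\ref{thm:lift} from a mixing estimate. Four lemmas are proved in the
appendices.

\subsection{Proof of Theorem~\ref{thm:main}}

Let $N_0=\lfloor N/200\rfloor$, and let $E$ be the span of the first $N_0$
coordinates of $\CC^N$. For $0\le d\le D$, let $\mu_d$ be the law of
\[
M=U_1(I_d\oplus U_3)U_2,
\]
where $U_1,U_2\in\U(N_0)\oplus I$ and $U_3\in\U(N-d)$ are independent and Haar
distributed. Such a matrix maps a hidden $d$-dimensional subspace of $E$ into
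$E$. Define a law $\PP_d$ on inputs as follows. Draw $M\sim\mu_d$, draw all
factors but $Y_t$ independently from Haar measure, and choose $Y_t$ so that
$M(X,Y)=M$. Each of $X$ and $Y$ is then Haar distributed.

Put $T=2t+1$. On vectors $v=(v_0,\dots,v_{2t})\in E\oplus(\CC^N)^{2t}$, Alice
and Bob define Hermitian matrices $\mathcal L_1$ and $\mathcal L_2$ by
\[
v^*\mathcal L_1v=\sum_{s=1}^t|v_{2s-1}-X_sv_{2s-2}|^2,\qquad
v^*\mathcal L_2v=\sum_{s=1}^t|v_{2s}-Y_sv_{2s-1}|^2+|P_{E^\perp}v_{2t}|^2 .
\]
We have $0\preceq\mathcal L_i\preceq3I$.

\begin{lemma}\label{lem:gap}
With $\PP_d$-probability $1-o(1)$, the kernel of $\mathcal L_1+\mathcal L_2$ has
dimension $d$, and all its other eigenvalues are at least $1/(6T^2)$.
\end{lemma}

The measure $\mu_d$ is singular, so we first smooth it. Let $U$ have a
continuous density on $\U(N)$, and let $w_d$ be the density of $UM$, where
$M\sim\mu_d$ is independent of $U$. The Fourier transform of $\mu_d$ vanishes on
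representations without a $\U(N-d)$-fixed vector. By (R2), $w_d$ is admissible.

\begin{lemma}\label{lem:query}
Let $1\le\Delta\le d\le D/2$ and $0\le q\le d/(100\Delta^2)$. For all $q$-frames
$V,W$, the numbers $\eta_a=\E[w_a(M)\mid MV=W]$, with $M$ Haar, satisfy
$\eta_{d-\Delta}+\eta_{d+\Delta}\ge1.9\,\eta_d$.
\end{lemma}

Apply Theorem~\ref{thm:lift} with $w=\frac32w_d$,
$w'=w_{d-\Delta}+w_{d+\Delta}$ and $Q=\lfloor d/(100\Delta^2)\rfloor$. Then let
$U$ concentrate at the identity. The smoothing replaces $Y_t$ by $UY_t$. Since
$Y$ is Haar distributed and translation is continuous in $L^1$, the probability
of each fixed rectangle converges. Hence every measurable rectangle satisfies
\begin{equation}\label{eq:rect}
\big(\tfrac32\PP_d-\PP_{d-\Delta}-\PP_{d+\Delta}\big)(S\times S')
\le4\exp\Big(-\frac{Dd}{200\,t\Delta^2}\Big).
\end{equation}

\paragraph{Choice of parameters.}
Let $n_*=r$ in part (a) and $n_*=n$ in part (b). For a large absolute constant
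$C_1$, set
\[
\xi=\max\{n_*^{C_1\gamma^{1/4}},\log^{10}n_*\},\qquad
t=\lceil10^7(\log n_*/\log\xi)^2\rceil,\qquad N=\lfloor n_*/(4T)\rfloor .
\]
If $\gamma_0$ is small and $n_0$ is large, then~\eqref{eq:par} holds and
$36T^2\gamma<1$. Take
\[
d=\lfloor\min\{r/4,D/2\}\rfloor,\qquad\Delta=\lfloor2\delta r\rfloor+1 .
\]
We have $\Delta\le2\sqrt r+1\le d$, because $r\ge100$ and $D\ge N^{5/8}/2$.

\paragraph{The reduction.}
View $\mathcal L_1$ and $\mathcal L_2$ as real symmetric matrices. This doubles
all multiplicities and gives dimension at most $n_*/2$.

In part (a), machine $i$ takes $\mathcal L_i/6$, and we put $\sigma=1$. In part
(b), choose $\sigma\in(c_1,1]$ with $\sigma(1-1/(36T^2))\le c_2$, which is
possible since $36T^2\gamma<1$. Machine $i$ then takes
$\sigma(I/2-\mathcal L_i/6)$. In both parts Alice appends the block $\sigma I_r$,
and both machines pad with zeros to dimension $n$.

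Let $a\in\{d-\Delta,d,d+\Delta\}$. By Lemma~\ref{lem:gap}, with
$\PP_a$-probability $1-o(1)$ the resulting matrix $A$ satisfies all the
promises. Its count is $r_0-2a$ in part (a), for a known integer $r_0$, and
$r+2a$ in part (b). In either case the count lies in $[r,2r]$, so an estimate
satisfying~\eqref{eq:goal} has additive error at most $2\delta r<\Delta$. With
one more bit, the machines accept if the estimate is within $\Delta$ of the
count for $a=d$.

The acceptance probability is at least $2/3-o(1)$ under $\PP_d$, and at most
$1/3+o(1)$ under $\PP_{d\pm\Delta}$. So for some value of the random bits, the
signed measure in~\eqref{eq:rect} gives the accepting set mass at least $1/4$.
This set is a disjoint union of at most $2^{\RC+1}$ rectangles. Therefore
\[
\RC\ge\frac{c\,Dd}{t\Delta^2}-O(1).
\]
Finally, $D\ge cn_*/(t\xi^3)$, $d\ge cr/(t\xi^3)$,
$\Delta\le3\max\{1,\delta r\}$ and $t^3\le\xi^{3/5}$. These give
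$\RC\ge n_*\xi^{-7}\Phi(r,\delta)$, which proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:lift}}

\begin{definition}
A continuous function $\phi:\U(N')^t\to\CC$ is \emph{$j$-spread} if, for every
$0\le i\le N'$ and all $i$-frames $A_1,B_1,\dots,A_t,B_t$, the average of
$|\phi|$ over $\{X:X_sA_s=B_s\text{ for all }s\}$ is at most $e^{D(i+j)}$.
\end{definition}

In particular, $\|\phi\|_1\le e^{Dj}$ and $\|\phi\|_\infty\le e^{D(N'+j)}$.

\begin{proposition}\label{prop:mix}
Let $3N/4\le N'\le N$, and let $f,g$ be $0$-spread probability densities on
$\U(N')^t$. For every admissible $w$ on $\U(N')$,
\[
\Big|\iint f(X)g(Y)w(M(X,Y))\,dX\,dY-\int w\Big|\le0.01\int w .
\]
\end{proposition}

We prove this in Section~\ref{sec:mix}. Both proofs use conditioning on paths. A
\emph{path of rank $q$} is a sequence of $q$-frames $V_0,\dots,V_{2t}$ with
$X_sV_{2s-2}=V_{2s-1}$ and $Y_sV_{2s-1}=V_{2s}$. Complete each $V_s$ to a
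unitary $G_s$. The inputs consistent with the path are
\[
X_s=G_{2s-1}(I_q\oplus X_s')G_{2s-2}^*,\qquad
Y_s=G_{2s}(I_q\oplus Y_s')G_{2s-1}^*,
\]
and they satisfy
\begin{equation}\label{eq:path}
M(X,Y)=G_{2t}\big(I_q\oplus M(X',Y')\big)G_0^* .
\end{equation}
A path can be extended by choosing a unit vector orthogonal to some $V_s$ and
revealing its images and preimages through all $2t$ factors. Suppose $X,Y$ are
independent and Haar, and each choice depends only on what has been revealed. By
induction, given the path, $X'$ and $Y'$ are independent and Haar.

\paragraph{An extremal rectangle.}
Put $u=w-w'$, $\nu=w+w'$ and $\beta=D/(2t)$. A \emph{restriction of rank $q$} is
the pair $(\tilde u,\tilde\nu)$ on $\U(N-q)$ obtained by composing $(u,\nu)$
with a map $M'\mapsto G'(I_q\oplus M')G^*$. For such a pair, write
\[
I(f,g)=\iint f(X)g(Y)\,\tilde u(M(X,Y))\,dX\,dY,\qquad |f|=\int f .
\]
Let $\kappa_q\in[0,1]$ be the least number such that
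$I(f,g)\le\kappa_q\int\tilde\nu$ for all restrictions of rank $q$ and all
measurable $f,g$ with values in $[0,1]$. It suffices to show
$\kappa_0\le e^{-\beta(Q+1)}$.

Suppose not. Choose $q\in\{0,\dots,N\}$ maximizing $\kappa_qe^{-\beta q}$, and
put $\kappa=\kappa_q$. Then
\begin{equation}\label{eq:kappa}
q\le Q,\qquad\kappa>e^{-\beta(Q+1)},\qquad
\kappa_{q+i}\le\kappa e^{\beta i}\quad(i\ge0).
\end{equation}
Fix a restriction of rank $q$, scaled so that $\int\tilde\nu=1$, for which
$\sup I\ge\kappa/2$. With $b=N^{-2}$, choose $f,g$ with values in $[0,1]$ that
maximize $I(f,g)/(|f||g|)^b$. The maximum is attained. Indeed,
$I(f,g)\le\|\tilde u\|_\infty|f||g|$ keeps $|f|$ and $|g|$ away from zero along
a maximizing sequence, and $I$ is continuous under weak convergence because its
kernel is continuous.

The product $M(X,Y)$ is Haar and independent of each one of $X,Y$, so
$I(f,g)\le\min\{|f|,|g|\}$. Hence $I(f,g)^{1-2b}\ge\kappa/2$. Since
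$\log(2/\kappa)\le N^2/10$, we obtain $I(f,g)\ge\kappa/4$.

\paragraph{The extremal rectangle is spread.}
Fix $i\ge1$ and $i$-frames $A_1,\dots,A_t$. Let $\mathcal B$ be an event
determined by $(X_sA_s)_s$, and put $p=|f1_{\mathcal B}|/|f|$. By maximality,
$I(f1_{\mathcal B^c},g)\le(1-p)^bI(f,g)$. Therefore
\[
I(f1_{\mathcal B},g)\ge bp\,I(f,g)\ge bp\kappa/4 .
\]
For an upper bound, grow a path until $V_{2s-2}$ spans the columns of $A_s$ for
every $s$. Its rank is at most $ti$, and it determines whether $\mathcal B$
occurs. Given the path, \eqref{eq:path} produces a restriction of rank at most
$q+ti$. So~\eqref{eq:kappa} gives
\[
I(f1_{\mathcal B},g)\le\kappa e^{\beta ti}\,
\E\big[1_{\mathcal B}(X)\,\tilde\nu(M(X,Y))\big]
=\kappa e^{Di/2}\,\PP[\mathcal B].
\]
Thus $p\le4N^2e^{Di/2}\PP[\mathcal B]\le e^{Di}\PP[\mathcal B]$. The same
argument applies to $g$.

Convolving $f/|f|$ and $g/|g|$ on the left with continuous approximate
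identities now gives $0$-spread densities that converge to them in $L^1$. Apply
Proposition~\ref{prop:mix} to the restrictions of $w$ and $w'$, and pass to the
limit. Since $q\le Q$, hypothesis~\eqref{eq:hyp} yields
\[
\frac{I(f,g)}{|f||g|}\le\int\tilde u+0.01\le-\frac1{19}+0.01<0 .
\]
This contradicts $I(f,g)\ge\kappa/4$. \qed

\subsection{Proof of Proposition~\ref{prop:mix}}\label{sec:mix}

For a representation $\rho_\lambda$, write
\[
\F_{\phi,\psi}(\lambda)=\iint\phi(X)\psi(Y)\rho_\lambda(M(X,Y))\,dX\,dY,\qquad
\hat\phi=\int\phi(X)\bigotimes_{s=1}^t\rho_\lambda(X_s)\,dX .
\]
For fixed matrices $\Xi_s$ of norm at most one, we have
\begin{equation}\label{eq:cs}
\Big\|\iint\phi(X)\psi(Y)\,\rho_\lambda(Y_tX_t)\Xi_t\cdots
\rho_\lambda(Y_1X_1)\Xi_1\,dX\,dY\Big\|\le\|\hat\phi\|_F\|\hat\psi\|_F .
\end{equation}
Indeed, the matrix element between unit vectors $x,y$ pairs the entries of
$\hat\psi$ bijectively with those of
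$\hat\phi\,(\Xi_1xy^*\otimes\Xi_2\otimes\dots\otimes\Xi_t)$, and
Cauchy--Schwarz applies.

Define the \emph{weight} $\omega(\lambda)=\sum_l\log\binom{N+l}{l}$, where $l$
runs over the row lengths of $\lambda$. By (R3),
$\dim\lambda\le e^{\omega(\lambda)}$. Call a row \emph{long} if its length
exceeds $L$, and \emph{short} otherwise. In the next two lemmas,
$N/2\le N'\le N$, $0\le j\le2D$, the functions $\phi,\psi$ are $j$-spread on
$\U(N')^t$, and $\mu\ne0$ is an admissible signature.

\begin{lemma}\label{lem:long}
If $\mu$ has no negative entries and all its rows are long, then
$\|\F_{\phi,\psi}(\mu)\|\le e^{2Dj-t\omega(\mu)/5}$.
\end{lemma}

\begin{lemma}\label{lem:short}
If all rows of $\mu$ are short and $\mu$ has $k$ boxes, then
$\|\F_{\phi,\psi}(\mu)\|\le e^{2Dj}N^{-1000k}$.
\end{lemma}

To reduce to these cases we condition on a path. Suppose that $\phi,\psi$ are
$0$-spread, and that $\rho_\mu$ occurs in the restriction of $\rho_\lambda$ to
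$I_j\oplus\U(N'-j)$. Then
\begin{equation}\label{eq:branch}
\|\F_{\phi,\psi}(\lambda)\|\le\dim\lambda\cdot
\sup\|\F_{\phi',\psi'}(\mu)\|,
\end{equation}
where the supremum is over $j$-spread functions on $\U(N'-j)^t$. To see this,
let $\Pi$ project onto a copy of $\rho_\mu$. By Schur's lemma,
$\E_G\,\rho_\lambda(G)\Pi\rho_\lambda(G)^*=(\dim\mu/\dim\lambda)I$. So it
suffices to bound $\|\F_{\phi,\psi}(\lambda)\rho_\lambda(G)\Pi\|$ for each $G$.
Condition on the path starting from the first $j$ columns of $G$, and
use~\eqref{eq:path} with $G_0=G$. The restrictions of $\phi$ and $\psi$ to this
path are $j$-spread, which proves~\eqref{eq:branch}.

We claim that every admissible $\lambda\ne0$ satisfies
\begin{equation}\label{eq:decay}
\|\F_{f,g}(\lambda)\|\le e^{-4\omega},\qquad\omega=\omega(\lambda).
\end{equation}
Let $j\le2D$ be the number of long rows, and let $\omega_0$ be the contribution
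of the short rows to $\omega$. Each long row has weight at least $L\log2$, so
$2Dj\le\omega$.

\emph{Case 1: $\omega_0\ge\omega/100$.} Shorten every long row to length $L$,
and delete $j$ zero entries. By (R2), the resulting signature $\mu$ may be used
in~\eqref{eq:branch}. If it has $k$ boxes, then $\omega_0\le k\log(N+1)$.
Lemma~\ref{lem:short} gives
$\|\F_{f,g}(\lambda)\|\le e^{2\omega}N^{-1000k}\le e^{-4\omega}$.

\emph{Case 2: $\omega_0<\omega/100$.} Let $\lambda'$ consist of the long rows.
By (R3), $\rho_\lambda\subset\rho_{\lambda'}\otimes\rho''$ with
$\dim\rho''\le e^{\omega_0}$. Expand $\rho''(M)$, a product of $2t$ unitaries,
into entries, and absorb the entries into $f$ and $g$. This gives
\[
\|\F_{f,g}(\lambda)\|\le e^{(2t+1)\omega_0}\sup\|\F_{\phi,\psi}(\lambda')\|,
\]
with the supremum over $0$-spread $\phi,\psi$. After complex conjugation if
necessary, the positive rows of $\lambda'$ have weight at least $0.49\,\omega$.
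By (R2), they form a signature $\mu$ that may be used in~\eqref{eq:branch}.
Lemma~\ref{lem:long} gives
\[
\|\F_{f,g}(\lambda)\|\le
\exp\big([0.01(2t+1)+2-0.098\,t]\,\omega\big)\le e^{-4\omega}.
\]

This proves~\eqref{eq:decay}. The Fourier coefficients of $w$ have norm at most
$\int w$. So the error in the proposition is at most $\int w$ times
\[
\sum_{\lambda\ne0\text{ admissible}}(\dim\lambda)^2\|\F_{f,g}(\lambda)\|
\le\prod_{l\ge1}\Big(1-\tbinom{N+l}{l}^{-2}\Big)^{-2}-1=O(N^{-2}).
\tag*{\qed}
\]

\section{Discussion}\label{sec:discussion}

We have shown that, for two machines and close thresholds, the cost of
estimating a generalized rank is $n\min\{r,1/(\delta^2r)\}$ up to a small power
of $n$. In particular, a constant spectral gap does not in general allow the
exact rank to be found with $\widetilde O(n)$ bits.

The strongest statement one could hope for is an $\Omega(n^2)$ bound for exact
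counting at \emph{every} fixed pair of thresholds. We have not proved it. At a
fixed gap our exponent is $2-O(\gamma^{1/4})$, and for wide gaps we do not
improve on the linear bound of~\cite{ZWJ}. The loss comes from the length of the
product. A spread rectangle can bias each factor slightly, so we need many
factors to damp the bias, while the gap falls as $t^{-2}$. Keeping $t$ fixed
seems to require an analogue of the Gap-Hamming inequality in place of
Proposition~\ref{prop:mix}. We also leave open the dependence on the number of
machines.

\appendix

\section{Proof of Lemma~\ref{lem:gap}}

For fixed unit vectors $x,y$ we have
$\PP[|x^*U_3y|\ge1/4]=(15/16)^{N-d-1}$. Take a union bound over two $1/4$-nets,
each of size at most $9^{2N_0}$. With probability $1-o(1)$, the upper left
corner of $U_3$ of order $N_0-d$ has norm at most $1/2$. On this event the
$d$-dimensional subspace $K=U_2^*(\CC^d\oplus0)$ satisfies $MK\subset E$, and
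\[
|P_{E^\perp}Mv_0|\ge\tfrac34|v_0|\qquad\text{for }v_0\in E,\ v_0\perp K .
\]
Each $v_0\in K$, followed through the $2t$ factors, gives a kernel vector.

Now suppose $v_0\perp K$, and put $y=v^*(\mathcal L_1+\mathcal L_2)v$, a sum of
$T$ squares. The triangle inequality and Cauchy--Schwarz give
$\frac34|v_0|\le\sqrt{Ty}$ and $|v_s|\le|v_0|+\sqrt{Ty}\le\frac73\sqrt{Ty}$.
Hence $|v|^2\le6T^2y$ on a subspace of codimension $d$. The min-max principle
completes the proof. \qed

\section{Proof of Lemma~\ref{lem:query}}

The case $q=0$ is trivial, so assume $1\le q,\Delta\le d/100$. By continuity we
may assume that $G_V=V^*P_EV$ is invertible. Let $|a-d|\le\Delta$. We use two
standard formulas~\cite{For}. The top $a$ rows $Z$ of a uniform $q$-frame in
$\CC^K$, where $K\ge a+q$, have density
\[
c_{K,a}\det(I-Z^*Z)^{K-a-q},\qquad
c_{K,a}=\pi^{-aq}\prod_{i=1}^q\frac{\Gamma(K-i+1)}{\Gamma(K-a-i+1)},
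\]
on $Z^*Z\prec I$. For $a\ge q$, the map $Z\mapsto B=Z^*Z$ sends Lebesgue measure
to a multiple, depending only on $q$, of
$\pi^{aq}\prod_{i=1}^q\Gamma(a-i+1)^{-1}\det(B)^{a-q}\,dB$.

Let $p(Z)$ be the first density with $K=N$. The top $a$ rows of $U_2V$ have
density
\[
p_V(Z)=c_{N_0,a}\det(G_V)^{q-N_0}\det(G_V-Z^*Z)^{N_0-a-q}
\qquad(Z^*Z\prec G_V).
\]
Given these rows, $I_a\oplus U_3$ makes the other rows uniform subject to
orthonormality. So $(I_a\oplus U_3)U_2V$ has density $p_V(Z)/p(Z)$ relative to a
uniform frame. Averaging over $U_1$ shows that, under $\mu_a$, the density of
$MV$ at almost every $W$ is
\[
\int\frac{p_V(Z)\,p_W(Z)}{p(Z)}\,dZ
=b(a)\int\Big(\frac{\det B\,\det(I-B)}{\det(G_V-B)\det(G_W-B)}\Big)^a
\,\tau_{V,W}(dB).
\]
Here $\tau_{V,W}$ is a positive measure that does not depend on $a$, and
\[
b(a)=\prod_{i=1}^q\frac{\Gamma(N-a-i+1)}{\Gamma(N_0-a-i+1)^2\,\Gamma(a-i+1)} .
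\]
The number $\eta_a$ is the average of this density at $U^*W$ over the smoothing
matrix $U$. By Cauchy--Schwarz,
$\eta_{d-\Delta}\eta_{d+\Delta}\ge\eta_d^2\,b(d-\Delta)b(d+\Delta)/b(d)^2$.
Since $0\le(\log\Gamma)''(x+1)\le1/x$, we have $(\log b)''\ge-4q/d$ on
$[d-\Delta,d+\Delta]$. Hence
\[
\eta_{d-\Delta}+\eta_{d+\Delta}\ge2e^{-2q\Delta^2/d}\,\eta_d\ge1.9\,\eta_d .
\tag*{\qed}
\]

\section{Proof of Lemma~\ref{lem:long}}

Let $\mu$ have $h\le D$ rows. Write $\tau(X)=\bigotimes_s\rho_\mu(X_s)$, an
irreducible representation of $\U(N')^t$ of dimension $J=(\dim\mu)^t$.
By~\eqref{eq:cs}, it suffices to show
$\|\hat\phi\|_F^2\le e^{2Dj-t\omega(\mu)/5}$. We bound a high moment of
$\theta(X)=\tr(\hat\phi^*\tau(X))$.

Let $x$ be the unit highest weight vector of $\tau$, and let $G\in\U(N')^t$. The
vector $\tau(XG)x$ depends only on the first $h$ columns of each $X_sG_s$. Its
coordinates are orthogonal functions of $X$, of squared norm $1/J$. Bessel's
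inequality and spreadness give
\[
|\hat\phi\,\tau(G)x|^2\le e^{2D(h+j)}/J .
\]
Put $p=\lfloor N/(\xi^{3/2}h)\rfloor$. Let $\mathcal V$ be the span of the
weight vectors of $\tau$ whose weight, in each of the $t$ factors, is supported
on the first $ph$ coordinates. Since $\mu\ge0$, this space is the irreducible
representation of $\U(ph)^t$ with signature $\mu$ in each factor. Let $\varkappa$
be its dimension. Averaging the last display over $G\,\U(ph)^t$ gives
\begin{equation}\label{eq:V}
\big\|\hat\phi\,\tau(G)|_{\mathcal V}\big\|_F^2\le\varkappa\,e^{2D(h+j)}/J .
\end{equation}

Decompose $\tau^{\otimes p}$ into orthogonal irreducible summands, with
projections $\Pi_a$, dimensions $J_a$ and unit highest weight vectors $x_a$.
Every signature that occurs has at most $ph$ rows, and all weights of $\tau$ are
nonnegative. So $x_a\in\mathcal V^{\otimes p}$, and there are at most
$\varkappa^p$ summands. Now
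$\theta^p=\tr((\hat\phi^{\otimes p})^*\tau^{\otimes p})$, so Schur orthogonality
and~\eqref{eq:V} give
\[
\|\theta^p\|_2\le\sum_a\frac{\|\hat\phi^{\otimes p}\Pi_a\|_F}{\sqrt{J_a}}
=\sum_a\Big(\E_G\big|(\hat\phi\,\tau(G))^{\otimes p}x_a\big|^2\Big)^{1/2}
\le\varkappa^p\Big(\frac{\varkappa\,e^{2D(h+j)}}{J}\Big)^{p/2}.
\]
By H\"older's inequality,
\begin{equation}\label{eq:long}
\|\hat\phi\|_F^2=\int\phi\,\theta
\le\|\phi\|_1^{1-\frac1{2p}}\|\phi\|_\infty^{\frac1{2p}}\|\theta\|_{2p}
\le e^{2Dj+Dh+DN/(2p)}\,\varkappa^{3/2}J^{-1/2}.
\end{equation}

It remains to estimate the dimensions. Put
$\omega_K(l)=\log\binom{K+l}{l}=\sum_{b=1}^K\log(1+l/b)$. The summands decrease,
so $\omega_{N'}(l)\ge\omega_N(l)/2$. For $l>L$ and
$K=\lfloor N\xi^{-3/2}\rfloor$,
\[
\omega_K(l)\le K\log\Big(\frac{eL}{K}\Big(1+\frac lL\Big)\Big)
=o\Big(L\log\Big(1+\frac lL\Big)\Big)=o(\omega_N(l)).
\]
Since $ph\le K$, (R3) gives $\log\varkappa=o(t\omega(\mu))$. Weyl's formula gives
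\[
\log\dim\mu\ge\sum_{a\le h}\big(\omega_{N'}(\mu_a)-\omega_h(\mu_a)\big)
\ge(\tfrac12-o(1))\,\omega(\mu).
\]
Finally, $Dh+DN/(2p)\le2hN\xi^{-3/2}=o(\omega(\mu))$. Substituting
in~\eqref{eq:long} proves the lemma. \qed

\section{Proof of Lemma~\ref{lem:short}}

We join Alice's input to a Haar input by a holomorphic curve, and expand
$\F_{\phi,\psi}(\mu)$ in a Taylor series along it. The high coefficients are
small because Bob's function is spread. The low coefficients are small
by~\eqref{eq:cs}. Write $\rho=\rho_\mu$.

We use two observations. First, for $i\le D$, the rectangular signature $(L^i)$
satisfies
\begin{equation}\label{eq:dim}
(\xi/4)^{Li}\le\dim(L^i)\le(4e\xi)^{Li},
\end{equation}
by the hook-content formula and (R3). Second, $\mu$ has at most $2L$ columns.
Suppose that to each column $\mathsf c$, of height $i$, we attach a function
$F_{\mathsf c}\ge0$ with $\int|\psi|F_{\mathsf c}^{2L}\le e^{Dj}y^{2Li}$. Then
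H\"older's inequality gives
\begin{equation}\label{eq:holder}
\int|\psi|\prod_{\mathsf c}F_{\mathsf c}\le e^{Dj}y^k .
\end{equation}

\paragraph{Step 1: a coupling.}
Put $\varrho^2=D\log N$. Consider measures $\pi$ on pairs $(X^0,X)$ with
$\sum_s\|X^0_s-X_s\|_F^2\le\varrho^2$, whose marginals are at most
$2e^{Dj}dX^0$ and $|\phi(X)|\,dX$. By weak compactness, one of them has maximal
mass. Let $S^0$ and $S$ be the sets where its two marginal densities are
strictly below these bounds.

The mass of $\pi$ is at most $e^{Dj}$, so $S^0$ has measure at least $1/2$. The
essential supports of $S^0$ and $S$ are at distance at least $\varrho$, since
otherwise we could add mass on a product of two small balls.
By~\eqref{eq:conc}, $S$ has measure at most $e^{-cN\varrho^2}$. As
$|\phi|\le e^{2DN}$, the part of $|\phi|\,dX$ not covered by $\pi$ has mass at
most $e^{-DN}$.

\paragraph{Step 2: a holomorphic curve.}
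Fix $(X^0,X)$ in the support of $\pi$, and fix $s$. Diagonalize
$\Theta=(X^0_s)^*X_s$ measurably, with eigenvalues $e^{\mathrm i\vartheta_a}$ and
$\pi\ge|\vartheta_1|\ge|\vartheta_2|\ge\cdots$. Since
$\|\Theta-I\|_F\le\varrho$, we have $|\vartheta_a|\le\xi^{-1/2}$ for $a>L$. Let
$\bar\vartheta\in(-\pi,\pi]$ be congruent to $\sum_{a\le L}\vartheta_a$ modulo
$2\pi$. Let $H$ be diagonal, with entries $\bar\vartheta/L$ for $a\le L$ and
$\vartheta_a$ for $a>L$. Then $\|H\|\le\xi^{-1/2}$, and
\[
\Theta e^{-\mathrm iH}=\diag(\zeta_1,\dots,\zeta_L)\oplus I,\qquad
\zeta_1\cdots\zeta_L=1 .
\]
This matrix is the product over $a<L$ of the blocks $\diag(y_a,y_a^{-1})$ on
coordinates $a,a+1$, where $y_a=\zeta_1\cdots\zeta_a$. Each block is unitarily
conjugate to the square of a plane rotation through an angle
$|\varphi|\le\pi/2$. That rotation equals
\[
\begin{pmatrix}1&-\tan\frac\varphi2\\0&1\end{pmatrix}
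\begin{pmatrix}1&0\\\sin\varphi&1\end{pmatrix}
\begin{pmatrix}1&-\tan\frac\varphi2\\0&1\end{pmatrix}.
\]
Grouping the blocks by the parity of $a$, we get
$\Theta e^{-\mathrm iH}=\prod_{b=1}^{12}(I+J_b)$. Here $J_b^2=0$, $\|J_b\|\le1$,
and $J_b$ is supported on the first $L$ coordinates. Define
\[
\Theta_s(z)=\prod_{b=1}^{12}(I+zJ_b)\,e^{\mathrm izH},\qquad
X_s(z)=X_s^0\,\Theta_s(z).
\]
This curve is entire and invertible, with $X_s(1)=X_s$. Put $R=\xi^{1/100}$, so
that $(1+R)^{24}\le\xi^{1/4}$. For $|z|\le R$, each of $Z=X_s(z)$ and
$Z=X_s(z)^{-1}$ satisfies
\begin{equation}\label{eq:Z}
Z^*Z\preceq e^{2\xi^{-1/4}}(I+\xi^{1/4}\Pi)
\end{equation}
for some orthogonal projection $\Pi$ of rank $L$. Now set
\[
\mathcal G(z)=\iint\frac{\phi(X)}{|\phi(X)|}\,\psi(Y)\,
\rho\big(M(X(z),Y)\big)\,dY\,d\pi(X^0,X)=\sum_{a\ge0}\mathcal G_az^a .
\]
By Step 1, $\|\F_{\phi,\psi}(\mu)-\mathcal G(1)\|\le e^{Dj-DN}$.

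\paragraph{Step 3: the high coefficients.}
Let $A$ be a uniform $i$-frame with $1\le i\le D$, and write
$\vol(B)=\det(B^*B)^{1/2}$. If $Z$ satisfies~\eqref{eq:Z}, then
\[
\vol(ZA)^2\le\exp\big(2i\xi^{-1/4}+\xi^{1/4}\|\Pi A\|_F^2\big).
\]
The function $\|\Pi A\|_F$ is $1$-Lipschitz, with mean square at most $2i/\xi$.
Since $L\xi^{1/4}=o(N)$, inequality~\eqref{eq:conc} gives
$\E\exp(L\xi^{1/4}\|\Pi A\|_F^2)\le2\exp(4Li\xi^{-3/4})$. Hence
\begin{equation}\label{eq:vol}
\E\vol(ZA)^{2L}\le2\exp(3Li\xi^{-1/4})\le e^{Li/t}.
\end{equation}

Fix $(X^0,X)$ and $|z|\le R$, and put $M=M(X(z),Y)$. Follow $A$ through the
factors of $M$, orthonormalizing after each one. Then $\vol(MA)$ is a product of
$t$ volumes of the form in~\eqref{eq:vol}. When $Y$ is Haar, the frames output
by $Y_1,\dots,Y_t$ are independent and uniform. Given these frames, $Y$ is
uniform on a set of the kind in the definition of spreadness. Therefore
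\[
\int|\psi(Y)|\,\E_A\vol(MA)^{2L}\,dY\le e^{D(i+j)}e^{Li}.
\]
By (R1) and Schur's lemma,
\[
\E_A\vol(MA)^{2L}=\frac{\|\rho_{(L^i)}(M)\|_F^2}{\dim(L^i)}
\ge\frac{\|\Lambda^iM\|^{2L}}{\dim(L^i)} .
\]
With~\eqref{eq:dim}, this gives
$\int|\psi|\,\|\Lambda^iM\|^{2L}\le e^{Dj}\xi^{2Li}$. Following the factors
backwards gives the same bound for $M^{-1}$.

By (R1), $\|\rho(M)\|$ is at most the product over columns of
$\|\Lambda^iM^{\pm1}\|$. So~\eqref{eq:holder} yields
$\|\mathcal G(z)\|\le e^{2Dj}\xi^k$ for $|z|\le R$, and Cauchy's estimate gives
\begin{equation}\label{eq:high}
\|\mathcal G_a\|\le e^{2Dj}\xi^{k-a/100}.
\end{equation}

\paragraph{Step 4: the low coefficients.}
We first bound $\|\hat\psi\|_F$, starting from
\[
\|\hat\psi\|_F^2=\iint\psi(Y)\overline{\psi(Y')}\prod_s\tr\rho(Y_s'^*Y_s)
\,dY\,dY' .
\]
Averaging over the orbit of the highest weight vector and using (R1), we have
for unitary $Z$
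\[
|\tr\rho(Z)|\le\dim\mu\cdot\E_G\prod_{\mathsf c}
|\det(A_{\mathsf c}^*ZA_{\mathsf c})| .
\]
Here $G$ is Haar, and for a column $\mathsf c$ of height $i$, the frame
$A_{\mathsf c}$ consists of the first or the last $i$ columns of $G$. Use this
for each $s$ with its own $G_s$, and fix $Y'$ and the $G_s$. The function
\[
F_{\mathsf c}(Y)=\prod_s|\det(A_{s,\mathsf c}^*Y_s'^*Y_sA_{s,\mathsf c})|
\]
depends only on the frames $Y_sA_{s,\mathsf c}$. By Schur orthogonality, its
$2L$-th Haar moment is $\dim(L^i)^{-t}$. Spreadness and~\eqref{eq:dim} give
$\int|\psi|F_{\mathsf c}^{2L}\le e^{Dj}(5/\xi)^{tLi}$. By~\eqref{eq:holder},
\begin{equation}\label{eq:psi}
\|\hat\psi\|_F\le e^{Dj}(\dim\mu)^{t/2}(5/\xi)^{tk/4}.
\end{equation}

Next consider the coefficient of $z^b$ in $\rho(\Theta_s(z))$. Its norm is at
most $C^k$, by Cauchy's estimate on the unit circle. Since $\Theta_s(z)$ is a
product of one-parameter groups, this coefficient lies in the span of products
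of at most $b$ Lie algebra operators $d\rho(e_{xy})$, where the $e_{xy}$ are the
matrix units. This fixed space has dimension at most $N^{3b}$. Choose an
Auerbach basis for it, so that the basis elements and the coordinate functionals
all have norm one.

Distribute the order $a$ among the $t$ curves, expand each coefficient in its
basis, and integrate out $X$. This writes $\mathcal G_a$ as a sum of at most
$2^{a+t}N^{3a}$ terms of the form~\eqref{eq:cs}. In each term, Alice's function
is a function $\chi(X^0)$ with $|\chi|\le2e^{Dj}C^{tk}$. Bessel's inequality
gives $\|\hat\chi\|_F\le2e^{Dj}C^{tk}(\dim\mu)^{-t/2}$.

Put $a_0=tk/(20\ell)$, so that $N^{3a_0}=\xi^{0.15\,tk}$. For $a\le a_0$,
inequalities~\eqref{eq:cs} and~\eqref{eq:psi} yield
\begin{equation}\label{eq:low}
\|\mathcal G_a\|\le e^{2Dj}C^{tk}\xi^{(0.15-0.25)tk}\le e^{2Dj}\xi^{-tk/20}.
\end{equation}

\paragraph{Conclusion.}
Sum~\eqref{eq:low} over $a\le a_0$ and~\eqref{eq:high} over $a>a_0$. We obtain
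\[
e^{-2Dj}\|\F_{\phi,\psi}(\mu)\|\le
(a_0+1)\xi^{-tk/20}+2\xi^kN^{-tk/(2000\ell^2)}+e^{-DN}.
\]
Since $t\ge10^7\ell^2$ and $1\le k\le2DL$, the right side is at most
$N^{-1000k}$. \qed

\section{Proof of Proposition~\ref{prop:upper}}\label{app:upper}

The construction in~\cite[Lemma~1]{ZWJ}, with Jackson's theorem for the inner
polynomial, gives a polynomial $P:[0,1]\to[0,1]$ of degree
$O(\log n/(c_1-c_2))$. It is within $1/(50n)$ of $0$ on $[0,c_2]$ and of $1$ on
$[c_1,1]$. For a standard Gaussian vector $x$, the variable $|P(A)x|^2$ has
variance at most $4r+1$, and its mean is within $0.1$ of the interval
$[\rank(A,c_1),\rank(A,c_2)]$.

Average $O(\Phi(r,\delta))$ independent copies. By Chebyshev's inequality, with
probability at least $0.9$ the result is within $\frac14\max\{1,\delta r\}$ of
its mean. The nearest integer then satisfies~\eqref{eq:goal}. Each
multiplication by $A$ costs $O(mn)$ numbers. As in~\cite{ZWJ}, a precision
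polynomial in the degree and in $\log(mn)$ makes rounding errors negligible.

For the last claim, let $B$ be a shared standard Gaussian matrix with $Cr$ rows
and $n$ columns. If $C$ is large, then with probability at least $0.9$ the
singular values of $B/\sqrt{Cr}$ on the range of $A$ lie in $[1/2,2]$. On this
event $BAB^{\mathsf T}/(4Cr)$ has the same rank as $A$, and its nonzero
eigenvalues lie in $(c_1/16,1]$. Run the protocol on this matrix. \qed

\end{document}
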